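# Collapsing and the differential form Laplacian under one-sided curvature bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lott proved that if a manifold $M$ with two-sided curvature bounds is Gromov–Hausdorff close to a smooth manifold $B$, then its form spectrum, up to level $d_{GH}(M,B)^{-2}$, is multiplicatively close to that of a flat superconnection on $B$. We remove the upper curvature bound: a lower bound on the curvature operator suffices. We also show that a lower bound on sectional curvature alone cannot give such a description with controlled superconnections. Positively curved metrics of diameter one on $S^8$ can have arbitrarily many arbitrarily small eigenvalues. This answers a question of Lott.

## 1. Results

Let $B$ be a closed connected Riemannian manifold of dimension $m\ge1$. A *flat superconnection* on a graded real vector bundle $E=\bigoplus_{q\ge0}E^q$ is an operator $A$ on $\Omega(B;E)$ of total degree one that satisfies the Leibniz rule and $A^2=0$; see [BL] and [L1, §5]. In a local homogeneous frame, $A=d+a$ for a matrix of forms $a$.

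A graded metric $h$ on $E$ gives a Laplacian $AA^*+A^*A$. Its eigenvalues in total degree $p$, zeros included, are denoted $\lambda_{p,j}(B;E)$. Those of the Hodge Laplacian $\Delta=\nabla^*\nabla+\mathcal W$ of $M$ are denoted $\lambda_{p,j}(M)$. Numbers $\lambda,\lambda'\ge0$ are *$\varepsilon$-close* if $e^{-\varepsilon}\lambda\le\lambda'\le e^{\varepsilon}\lambda$.

### Previous work

Lott [L1, Theorems 2 and 3] proved the following. If $|\sec_M|\le K$ and $\delta=d_{GH}(M,B)$ is small, there is $(E,A,h)$ in a compact family whose eigenvalues are $\varepsilon$-close to those of $M$ below $\mathrm{const}\cdot\delta^{-2}$. He extended this analysis to singular limits in [L2]. Both papers rest on the nilpotent structures of [CFG], which require two-sided bounds. With curvature operator bounded only from below, collapse is more varied [L4]. For example, the fibres can be spheres.

To my knowledge, no such description was known under one-sided bounds. The closest results are these:

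- For functions, spectral convergence holds under a lower Ricci bound [CC2]. For 1-forms, it holds under two-sided Ricci bounds without collapse [H].
- A lower bound on the curvature operator and a diameter bound give lower bounds for $\lambda_{p,j}$ with $j$ large [Bé].
- Under a lower sectional curvature bound, there are upper eigenvalue bounds [L5] and examples with small eigenvalues [L3]. The examples with many small eigenvalues in [AT] normalize the volume rather than the diameter.
- The recent estimates under lower Ricci bounds in [E] assume a lower bound on the injectivity radius.

Lott [L5, Remark 4.42] raised the question whether a lower sectional curvature bound gives lower eigenvalue bounds in terms of the diameter.

### New results

**Theorem A.** *Given $B$, $n\ge m$, $K\ge0$ and $\varepsilon>0$, there are positive constants $c,C_1,C_2,\dots$ with the following property. Let $M$ be a closed connected Riemannian $n$-manifold, let $0<r\le c$, and suppose*
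$$\sec_M\ge-K,\qquad \mathcal W\ge-c\,r^{-2},\qquad d_{GH}(M,B)\le c\,r .$$
*Then there is a smooth flat superconnection $(E,A,h)$ on $B$ such that:*

1. $\operatorname{rank}E^q\le\binom{n-m}{q}$.
2. *Over each ball of radius $r$ there is a homogeneous orthonormal frame in which $A=d+a$, with $|a|\le\varepsilon/r$ and $|\nabla^ka|\le C_kr^{-k-1}$.*
3. *$\lambda_{p,j}(M)$ and $\lambda_{p,j}(B;E)$ are $\varepsilon$-close whenever one of them is at most $c\,r^{-2}$.*

The comparison is multiplicative, so it captures Betti numbers and arbitrarily small eigenvalues.

If the curvature operator is at least $-K$, then $\sec\ge-K$ and $\mathcal W\ge-n^2K$ [GM]. Taking $r=\delta/c$ therefore gives Lott's Theorem 2 under weaker hypotheses.

**Corollary B.** *There is $c'=c'(B,n,K,\varepsilon)>0$ with the following property. Let $0<\delta=d_{GH}(M,B)\le c'$. Suppose that the curvature operator of $M$ is at least $-K$, or that $-K\le\sec_M\le c'\delta^{-2}$. Then the spectrum of $M$ below $c'\delta^{-2}$ is $\varepsilon$-close to that of a flat superconnection satisfying (1).*

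Fixing $r$ instead gives compactness, and extends Lott's count of small eigenvalues.

**Corollary C.** *Let $M_i^n\to B$ with curvature operator at least $-K$, and let $\varepsilon,\Lambda>0$. Along a subsequence, there is a single $(E,h)$ satisfying (1), with flat superconnections $A_i\to A_\infty$ in $C^\infty$, such that the spectra of $M_i$ and $A_i$ are $\varepsilon$-close below $\Lambda$. The number of $j$ with $\lambda_{p,j}(M_i)\to0$ equals $\dim H^p(A_\infty)$.*

*Proof.* Fix $r\le c$ with $cr^{-2}\ge\max(\Lambda,n^2K)$. The orthogonal transition functions $g$ between the frames in (2) satisfy $dg=ga'_{[1]}-a_{[1]}g$, where $[1]$ denotes the 1-form part. So they are bounded in $C^\infty$. By Arzelà–Ascoli, along a subsequence the bundles can be identified isometrically so that the $A_i$ converge. Their eigenvalues then converge, and Hodge theory gives the last claim. ∎

The hypothesis on $\mathcal W$ cannot be dropped.

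**Theorem D.** *For every $N$ and $\eta>0$, there is a smooth metric on $S^8$ with $\sec>0$, diameter $1$ and $\lambda_{3,N}<\eta$.*

This answers Lott's question in the negative. It also shows that Theorem A and Corollary C fail if only $\sec\ge-K$ is assumed. Indeed, products of $B$ with small copies of these spheres converge to $B$ with unboundedly many eigenvalues tending to zero. Conditions (1) and (2), with $r$ fixed, do not allow this.

**Remarks.** Our constants are not effective. Our superconnections may have components of any form degree, whereas Lott's stop at degree two.

The parameter $r$ is unavoidable: with a one-sided bound, a single compact family cannot work up to level $\delta^{-2}$. To see this, take $M_i=B\times F_i$, where $F_i$ are Berger 3-spheres with positive curvature operator and diameter $\delta_i$. Arrange that the first positive form eigenvalue $\mu_i$ of $F_i$ satisfies $1\ll\mu_i\ll\delta_i^{-2}$. The eigenvalue counting function of $M_i$ is twice that of $B$ below $\mu_i$, and asymptotically at least four times that of $B$ far above $\mu_i$. A compact family on a fixed bundle obeys a single uniform Weyl law.

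**Plan.** There is no model metric to reduce to, so we work with the de Rham complex itself. Section 4 identifies its blow-up limits. Section 5 finds a scale at which all these limits have the same rank. Section 6 constructs an exactly flat superconnection and an exact cochain map into it, and Section 7 compares spectra. Section 8 proves Theorem D and is independent of the rest.

## 2. Tools

We use three published results.

**Fibration [Y].** Suppose $\sec_M\ge-1$, $|\sec_B|\le1$, $\operatorname{inj}B\ge1$, and $d_{GH}(M,B)$ is small in terms of $n$. Then there is a smooth fibre bundle $f:M\to B$ that is a $\tau$-Gromov–Hausdorff approximation, with $e^{-\tau}|X|\le|df(X)|\le e^\tau|X|$ for $X$ orthogonal to the fibres. Here $\tau\to0$ as $d_{GH}(M,B)\to0$.

**Almost splitting [CC1, CC2].** Suppose $\operatorname{Ric}\ge-o(1)$ and $(M_i,x_i)\to(\mathbb R^m,0)$. Then the normalized volume measures converge to Lebesgue measure. On each ball of fixed radius, the coordinates are uniform limits of harmonic functions $u^a$ with $|\nabla u^a|\le C$, such that $|\langle\nabla u^a,\nabla u^b\rangle-\delta_{ab}|+|\operatorname{Hess}u^a|^2$ has mean value $o(1)$.

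**Smoothing [GW].** A $1$-Lipschitz function with $\operatorname{Hess}\le C$ in the barrier sense is, on compact sets, a uniform limit of smooth functions with $|\nabla\psi|\le1+o(1)$ and $\operatorname{Hess}\psi\le C+1$.

Put $D=d+d^*$. An operator has *propagation* $\le\rho$ if it enlarges supports by at most $\rho$. Let $\chi$ be the Fourier transform of a smooth even probability density supported in $[-1,1]$. Then $|\chi|\le1$ and $1-\chi(\lambda)\le\lambda^2/2$.

By finite propagation speed, as in [CGT], $\chi(tD)$ has propagation $\le t$. Put
$$S=\chi(D),\qquad S_1=d^*\frac{1-\chi(D)}{D^2}.$$
Both are bounded with propagation $\le1$, and $1-S=dS_1+S_1d$.

**Lemma 2.1.** *If $\mathcal W\ge-1$ and $0<t\le1$, then, with $C=C(n)$,*
$$|\omega(x)|\le C\operatorname{vol}B(x,t)^{-1/2}\,\|(1+t^2\Delta)^n\omega\|,\tag{2.1}$$
$$|\chi(tD)\omega|(x)+t|D\chi(tD)\omega|(x)\le C\operatorname{vol}B(x,t)^{-1/2}\,\|\omega\|_{L^2(B(x,2t))}.\tag{2.2}$$

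*Proof.* The hypothesis includes $\operatorname{Ric}\ge-1$. Heat kernel domination [Bé] and the Li–Yau bound [LY] give $\operatorname{tr}e^{-t^2\Delta}(x,x)\le C/\operatorname{vol}B(x,t)$. By volume comparison, orthonormal eigenforms then satisfy
$$\sum_{\lambda_j\le4^kt^{-2}}|\omega_j(x)|^2\le \frac{C2^{kn}}{\operatorname{vol}B(x,t)}.$$
Summing over $k$ and using Cauchy–Schwarz gives (2.1). For (2.2), cut $\omega$ off outside $B(x,2t)$ and apply (2.1). ∎

## 3. Set-up for Theorem A

Take for $C_k$ the constants produced in Section 6, which depend only on $k,n,B$. Suppose the theorem fails. Then for $c=1/i$ there is a counterexample $(M_i,r_i)$. Put $\delta_i=r_i/i$.

Fix a nonprincipal ultrafilter. Limits, boundedness and $o(1)$ refer to it, and statements are asserted for almost all $i$. A quantity that tends to zero along every sequence of base points tends to zero uniformly: choose base points where it is nearly largest. We often omit the index $i$.

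We use the scales $s_i=r_i(\log i)^\nu$, for $\nu=0,1,2,\dots$. Each satisfies
$$s_i\ge r_i,\qquad s_i\to0,\qquad\delta_i/s_i\to0,\qquad s_i^2/(i\,r_i^2)\to0.\tag{3.1}$$
Working *at scale $s$* means multiplying the metrics of $M$ and $B$ by $s^{-2}$. Then $\sec\ge-o(1)$ and $\mathcal W\ge-o(1)$, and there is a fibration $f:M\to B$ with $\tau=o(1)$. Write $M(b,\rho)=f^{-1}(B(b,\rho))$.

We shall contract balls by gradient flows of semiconcave functions, in the manner of Sharafutdinov and Perelman–Petrunin; see [P].

**Lemma 3.1.** *There are $\ell\in(0,\operatorname{inj}(B)/10)$ and $C$ such that the following hold for all $y\in M$.*

*(i) In the original metric, there is a smooth map $\Psi_y:B(y,\ell)\to B(y,C\delta_i)$ with $|d\Psi_y|\le C$, homotopic to the inclusion inside $B(y,2\ell)$.*

*(ii) At scale $s$, there is a smooth flow $\Phi_y^t$ with the following property. For bounded $t\ge0$ and $\operatorname{dist}(z,y)=o(1/s)$, its speed and $|d\Phi_y^t|$ are at most $1+o(1)$, and*
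$$\operatorname{dist}(\Phi_y^tz,y)\le\max(\operatorname{dist}(z,y)-t,0)+o(1).$$

*Proof.* Work in the original metric and put $\ell_0=\operatorname{inj}(B)/4$. On $B(y,\ell_0)$ consider the function $\operatorname{dist}(\cdot,M\setminus B(y,2\ell_0))-2\ell_0$. It is $1$-Lipschitz, and has $\operatorname{Hess}\le C$ because $\sec\ge-K$. Since short geodesics in $B$ extend as minimizers, it is within $C\delta_i$ of $-\operatorname{dist}(y,\cdot)$.

Smooth it to a function $\psi_y$ with the same bounds and $|\nabla\psi_y|\le1+o(1)$. Taylor's formula along a segment from $z$ to $y$, of length $\rho$, gives
$$|\nabla\psi_y|(z)\ge1-C\delta_i/\rho-C\rho.$$
Along the gradient flow, $\psi_y$ grows at rate $|\nabla\psi_y|^2$, and the time-$t$ map has derivative at most $e^{Ct}$. For small $\ell$, the rate is at least $1/2$ while $C'\delta_i\le\rho\le2\ell$. So the time-$4\ell$ map gives (i).

At scale $s$, the function $\psi_y/s$ equals $-\operatorname{dist}(y,\cdot)+o(1)$ and has Hessian at most $o(1)$. Its gradient has norm $1+o(1)$ wherever the distance to $y$ is bounded below and is $o(1/s)$. Its gradient flow gives (ii). ∎

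## 4. Blow-up of the de Rham complex

Fix a scale and a base sequence $b_i\in B$. Use normal coordinates at $b_i$ to write $f=(f^1,\dots,f^m)$. Multiply the measure of $M$ by a constant so that its pushforward converges to Lebesgue measure, and multiply forms by the inverse square root of that constant. This is an $L^2$ isometry commuting with all our operators. We do it tacitly whenever a base sequence is fixed.

Call a sequence of smooth forms $(\omega_i)$ *regular* if its supports lie in $M(b_i,\rho)$ for some fixed $\rho$, and $\|D^k\omega_i\|$ is bounded for each $k$. By (2.1), regular sequences are uniformly bounded.

The *ultraproduct* of the spaces $L^2\Omega(M_i)$ is the Hilbert space of bounded sequences modulo null sequences. Let $\mathcal R$ be the subspace of classes of regular sequences, and $\mathcal H$ its closure. The operators $d$ and $d^*$ act on $\mathcal R$, since $\|D\omega\|^2\le\|\omega\|\|D^2\omega\|$. Put $\Lambda=\Lambda^*(\mathbb R^m)^*$. Tensor products follow the graded sign rule.

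**Proposition 4.1.** *There is a graded Euclidean complex $(V,v)$ with $\dim V^q\le\binom{n-m}q$, and a graded isometry $\mathcal H\cong L^2(\mathbb R^m;\Lambda\otimes V)$. Under it, the operators $\varphi\circ f$, $df^a\wedge$ and $d$ become $\varphi$, $dx^a\wedge$ and $d_{\mathbb R^m}+v$. Moreover:*

*(i) $\mathcal R=C_c^\infty$, and regular representatives can be chosen with support over any given neighbourhood of the support.*

*(ii) If $(\xi_i)$ and $(\eta_i)$ are regular, then $\langle\xi_i,\eta_i\rangle-\langle\xi,\eta\rangle\circ f\to0$ in $L^1$.*

*(iii) If $(\xi_i)$ is regular and $f(z_i)\to z$, then $\lim|\xi_i(z_i)|\le C|\xi(z)|$.*

*Proof.* **The operator $D$.** After complexification, the groups $e^{\sqrt{-1}\,tD}$ preserve $\mathcal R$, by finite propagation, and are differentiable on it. Hence $D$ and $\Delta=D^2$ are essentially self-adjoint on $\mathcal R$, and $\chi(tD)$ can be computed on representatives. Put $\mathcal H^1=\operatorname{Dom}D$. Both $d$ and $d^*$ extend to $\mathcal H^1$.

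Suppose $(\omega_i)$ has bounded supports and $\|\omega_i\|+\|D\omega_i\|$ is bounded. Its class $\omega$ lies in $\mathcal H$, because $\|\chi(tD)\omega_i-\omega_i\|\le Ct$. Testing against $\mathcal R$ shows that $\omega\in\mathcal H^1$, and that $d\omega$ and $d^*\omega$ are the projections to $\mathcal H$ of $(d\omega_i)$ and $(d^*\omega_i)$.

**The horizontal operators.** Let $u^a$ be harmonic splitting functions with $u^a-f^a\to0$. For a cutoff $\zeta\ge0$,
$$\int\zeta|du^a-df^a|^2=\int\zeta\big(|df^a|^2-|du^a|^2\big)-2\int(u^a-f^a)\langle du^a,d\zeta\rangle\to0.$$
Let $\theta^a=df^a\wedge$, with adjoint $\iota_a$. In the limit these satisfy the canonical anticommutation relations. On regular sequences we may replace $df^a$ by $du^a$.

Bochner's formula gives $\|\nabla\omega_i\|^2\le\|D\omega_i\|^2+o(1)$, and $\operatorname{Hess}u^a\to0$ in $L^2$. Thus $\|D\theta^a\omega\|+\|D\iota_a\omega\|\le C\|D\omega\|$ on $\mathcal R$. So $\theta^a$ and $\iota_a$ preserve $\mathcal H$ and $\mathcal H^1$. So does multiplication by a bounded smooth function $\varphi$ with bounded gradient, and $[d,\varphi]=\sum_a(\partial_a\varphi)\theta^a$.

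Put $P_a=d\iota_a+\iota_ad:\mathcal H^1\to\mathcal H$. Cartan's formula and the Hessian estimate give, for $\omega,\eta\in\mathcal R$,
$$(P_a\omega,\eta)=\lim\,(\nabla_{\nabla u^a}\omega_i,\eta_i).$$
As $u^a$ is harmonic, $P_a$ is skew-symmetric. Equivalently, $d^*\theta^a+\theta^ad^*=-P_a$. Also $d\theta^a+\theta^ad=0$. These identities show that $(\theta^a\omega,\Delta\eta)$ and $(\theta^a\Delta\omega,\eta)$ both equal
$$-(\theta^ad\omega,d\eta)-(\theta^ad^*\omega,d^*\eta)-(\iota_ad\omega,d^*\eta).$$
Hence $\theta^a$ and $\iota_a$ commute with the spectral projections of $\Delta$.

**Translations.** On a bounded spectral subspace of $\Delta$, the operators $d,d^*,\theta^a,\iota_a,P_a$ are all bounded. By its definition, $P_a$ commutes with $d$ and $\theta^b$. Being skew, it also commutes with $d^*$ and $\iota_b$, and therefore with $P_b$. So the $P_a$ generate an orthogonal representation $U$ of $\mathbb R^m$ commuting with $d,d^*,\theta^a,\iota_a$.

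On $\mathcal H^1$ we have $[P_a,\varphi]=\partial_a\varphi$. Differentiating in $t$ then gives $U(t)\varphi U(-t)=\varphi(\cdot+t)$. By the Stone–von Neumann theorem, $\mathcal H=L^2(\mathbb R^m;\mathcal V)$ for a Hilbert space $\mathcal V$, with $P_a=\partial_a$. The grading, the real structure, $\theta^a$ and $\iota_a$ commute with real functions and translations, so they act on $\mathcal V$. The anticommutation relations give $\mathcal V=\Lambda\otimes V$, where $V=\bigcap_a\ker\iota_a$.

**The dimension bound and (ii).** For regular sequences, the function $\langle\xi_i,\eta_i\rangle$ has gradient bounded in $L^1$. By the local Poincaré inequality under a lower Ricci bound, it is within $Ct$ in $L^1$ of its averages over $t$-balls. These averages converge to those of $\langle\xi,\eta\rangle$. By $L^2$ approximation, the conclusion of (ii) holds for any boundedly supported representatives of $\xi,\eta\in\mathcal H$ with $\langle\xi,\eta\rangle$ continuous.

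Apply this to finitely many orthonormal vectors of $V^q$, multiplied by a cutoff. At some point of $M_i$, their representatives are almost orthonormal and almost annihilated by all $\iota_a$. Thus $\dim V^q\le\binom{n-m}q$.

**The differential.** The operator $v=d-\sum_a\theta^aP_a$ commutes with translations, so it is a matrix-valued Fourier multiplier. It commutes with multiplication by characters, so the multiplier is constant. It anticommutes with $\theta^a$ and $\iota_a$, so it comes from a degree-one map of $V$. Finally $v^2=0$, since $d^2=0$.

**Proof of (i) and (iii).** Ellipticity gives $\mathcal R\subset C_c^\infty$. Conversely, let $\xi\in C_c^\infty$ and cut off any representative. For fixed $t$ and $k$ we have $\lim\|D^k\chi(tD)\xi_i\|\le\|D^k\xi\|$. So $\chi(t_iD)\xi_i$ is a regular representative if $t_i\to0$ slowly enough.

For (iii), (2.1) gives $|\xi_i-\chi(tD)\xi_i|=O(t^2)$. By (2.2), $\lim|\chi(tD)\xi_i|^2(z_i)$ is at most $C$ times the mean of $|\xi|^2$ over $B(z,2t)$. Let $t\to0$. ∎

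We identify the cohomology $H(V,v)$ with $\ker(v+v^*)$.

## 5. Choice of scale

**Lemma 5.1.** *At a given scale, $\dim H(V,v)$ is independent of the base sequence.*

*Proof.* By chaining, it suffices to compare base sequences $b,b'$ whose original distance is at most $\ell/2$. Primes refer to $b'$. We construct a Lipschitz map of degree $\pm1$ between neighbourhoods of the two fibres.

Let $X=f^{-1}([0,10]^m)$ in the coordinates at $b$, and let $o=(5,\dots,5)$. Choose $y$ over $b'$. Choose $y_a$ over the point at distance $L_i$ from $b'$ on the $a$-th positive coordinate axis, where $L_i\to\infty$ slowly. By Lemma 3.1(ii), in the coordinates at $b'$ the flow $\Phi_{y_a}^t$ converges to translation by $t$ along that axis. Define
$$\Theta(z)=\Phi_{y_m}^{f^m(z)}\circ\cdots\circ\Phi_{y_1}^{f^1(z)}(\Psi_yz),\qquad z\in X.$$
Then $|d\Theta|\le C$, and $f'\circ\Theta-f\to0$ uniformly in the respective coordinates.

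The map $\Theta$ is homotopic to the inclusion within the part of $M$ over a ball $O$ of original radius $3\ell$. Trivialize that part as $O\times F$. The $F$-component of $\Theta$ is homotopic to the projection. So $\Theta$ is homotopic to the product of the coordinate identification with $\mathrm{id}_F$, through maps that keep $\partial X$ away from $M'(o,1)$. The homotopy also identifies the orientation bundles. By Stokes' theorem, in unnormalized measures,
$$\int_X\Theta^*\zeta=\pm\int_M\zeta\tag{5.1}$$
for every orientation-twisted $n$-form $\zeta$ supported in $M'(o,1)$. Applying this to a bump density, and then exchanging $b$ and $b'$, shows that the two volume normalizations are comparable.

Let $w\in\ker(v'+v'^*)$ be homogeneous. Let $\omega_i$ be a regular representative of a form equal to $w$ on a large ball. By Proposition 4.1(iii), $\alpha_i=\Theta^*\omega_i$ is bounded and $d\alpha_i\to0$ uniformly. Cut $\alpha_i$ off near $\partial X$. Then $(S\alpha_i)$ is regular, and its class is closed on $B(o,3)$. By the Poincaré lemma, the cohomology of $d_{\mathbb R^m}+v$ on that ball is $H(V,v)$. Choosing representatives linearly in $w$, we obtain a graded linear map $H(V',v')\to H(V,v)$.

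Suppose $w$ is in its kernel. Since $1-S=dS_1+S_1d$, we have $\alpha_i=d\gamma_i+o(1)$ in $L^2(M(o,2))$, with $\gamma_i$ bounded in $L^2$.

Take a bump function $\varphi\ge0$ supported in $B(o,1/2)$. The form $\varphi w$ is coclosed, because $\iota_aw=0$ and $v'^*w=0$. It has a regular representative $\beta_i$ supported in $M'(o,1)$, and $d^*\beta_i\to0$ uniformly. Integration by parts gives
$$\int_X\alpha_i\wedge\Theta^*(*\beta_i)\to0.$$
By (5.1), $|w|^2\int\varphi=0$. So the map is injective, and the lemma follows by symmetry. ∎

Let $N_\nu$ be this common dimension at the $\nu$-th scale.

**Lemma 5.2.** *At scale number $\nu+1$, every base sequence has $\dim V\le N_\nu$.*

*Proof.* Take regular representatives of forms that equal an orthonormal basis of $\Lambda\otimes V$ on the unit ball. They and their images under $D$ are uniformly bounded. By Proposition 4.1(ii), their pointwise Gram matrix tends to the identity in mean over that ball. By a covering of bounded multiplicity, the same holds on some sequence of balls of radius $1/\log i$.

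Pass to scale number $\nu$, based at these balls, rescaling each degree so as to preserve pointwise norms. The forms remain bounded, and now $D\omega_i\to0$ uniformly. Using cutoffs, they define bounded solutions of $D\omega=0$ in the new model $(\tilde V,\tilde v)$. They are linearly independent, by the convergence of the Gram matrix.

In that model $D^2=\Delta_{\mathbb R^m}+(\tilde v+\tilde v^*)^2$. So bounded solutions are constants in $\Lambda\otimes H(\tilde V,\tilde v)$. Thus $2^m\dim V\le2^mN_\nu$. ∎

Hence $N_{\nu+1}\le\dim V\le N_\nu$ at scale number $\nu+1$. Choose $\nu$ with $N_{\nu+1}=N_\nu=:N$, and work from now on at scale number $\nu+1$. Then
$$v=0\quad\text{and}\quad\dim V=N\qquad\text{for every base sequence.}\tag{5.2}$$

## 6. The superconnection

In this section $C$ and $C_k$ depend only on $n$, $B$ and $k$. Put $\rho_0=7m+4$ and $R=14m+20$. Choose a maximal $1$-separated set $\{b_\alpha\}$ in $B$, and a partition of unity $\varphi_\alpha$ supported in $B(b_\alpha,2)$ with $|\nabla^k\varphi_\alpha|\le C_k$.

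### Step 1. A cochain map that looks inward

Let $\Phi_\alpha^t$ be the flow of Lemma 3.1(ii) towards a point over $b_\alpha$, and let $X_\alpha$ be its generator. The map $\Phi_\alpha=\Phi_\alpha^R$ sends $M(b_\alpha,R)$ into $M(b_\alpha,o(1))$. Define
$$I_\alpha=\mathbf 1_{M(b_\alpha,R)}\int_0^R(\Phi^t_\alpha)^*\iota_{X_\alpha}\,dt,\qquad G_\alpha=SI_\alpha S.$$
On $M(b_\alpha,R)$ we have $\Phi_\alpha^*-1=dI_\alpha+I_\alpha d$. The operator $I_\alpha$ is bounded in the supremum norm. So (2.2) and volume doubling show that $G_\alpha$, $dG_\alpha$ and $G_\alpha d$ have $L^2$ operator norm at most $C$.

On forms on $B$ with values in $\Omega(M)$, put
$$\mathbb D=d_B+d_M,\qquad G=\sum_\alpha\varphi_\alpha G_\alpha,\qquad \Pi=S^2+\mathbb DG+G\mathbb D.$$
The operator $\Pi$ is $\Omega(B)$-linear, has total degree zero, and commutes with $\mathbb D$. Let a subscript $0$ denote the part of form degree zero on $B$. Then $\Pi=\Pi_0+\sum_\alpha d\varphi_\alpha\,G_\alpha$, and
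$$\Pi_0(b)\omega=\sum_\alpha\varphi_\alpha(b)\,S\Phi_\alpha^*S\omega\qquad\text{on }M(b,R-4).$$

This restriction depends only on $\omega|_{M(b,4)}$. For $b\in\operatorname{supp}\varphi_\alpha$, the restriction of $G_\alpha\omega$ to $M(b,\rho)$ depends only on $\omega|_{M(b,\rho+7)}$. Every nonzero monomial in $Q=\Pi^{m+1}$ contains a factor $\Pi_0$. Consequently,
$$Q(b)\omega|_{M(b,\rho_0+12)}\ \text{ depends only on }\ \omega|_{M(b,\rho_0)}.\tag{6.1}$$

Put $U_\alpha=M(b_\alpha,\rho_0+6)$. For $b\in B(b_\alpha,5)$, we have $M(b,\rho_0+1)\subset U_\alpha\subset M(b,\rho_0+11)$. By (6.1), $Q(b)$ induces an operator $Q^\alpha(b)$ on $\Lambda T_b^*B\otimes L^2\Omega(U_\alpha)$. Its $k$-th derivatives in $b$ are bounded by $C_k$.

### Step 2. The operator $Q_0^\alpha$ is almost a projection

Fix a base sequence $b\in B(b_\alpha,5)$ and pass to the ultraproduct of $L^2\Omega(U_\alpha)$. Only boundedly many indices $\beta$ have $\varphi_\beta(b)\ne0$. For these, let $\operatorname{ev}_\beta\xi\in V$ be the $\Lambda^0\otimes V$ component of a model form $\xi$ at the limit of $b_\beta$. Define
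$$p_\beta\omega=\operatorname{ev}_\beta(S\omega),\qquad J_\beta w=(S\Phi_\beta^*w_i)|_{U_\alpha}.$$
Here $\omega$ is extended by zero, and $w_i$ is a regular representative of a form equal to $w\in V$ on a large ball. We claim that
$$S\Phi_\beta^*S=J_\beta p_\beta,\qquad p_\gamma J_\beta=1.\tag{6.2}$$

Suppose $\xi\in C_c^\infty$ and $\operatorname{ev}_\beta\xi=0$. Then $\xi=\xi'+d\xi''$, where $\xi',\xi''\in C_c^\infty$ both vanish at the limit of $b_\beta$: take $\xi''$ with suitable linear coefficients near that point. By Proposition 4.1(iii), $\Phi_\beta^*\xi_i'$ and $\Phi_\beta^*\xi_i''$ tend to zero uniformly. As $Sd$ is bounded, $S\Phi^*_\beta\xi_i\to0$ on $U_\alpha$. This proves the first identity.

For the second, $dw_i\to0$ uniformly on the large ball, because $v=0$. Hence $\Phi_\beta^*w_i=w_i+dI_\beta w_i+o(1)$. Apply $\operatorname{ev}_\gamma S^2$, using $Sw=w$ and $\operatorname{ev}_\gamma\circ\, d=0$.

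Put $J=\sum\varphi_\beta(b)J_\beta$ and $p=\sum\varphi_\beta(b)p_\beta$. By (6.2), $pJ=1$, and every power of $\sum\varphi_\beta(b) J_\beta p_\beta$ of exponent at least two equals $Jp$. So the limit of $Q_0^\alpha(b)$ is the projection $Jp$, of rank $N$. This holds on all bounded sequences, so
$$\|(Q_0^\alpha)^2-Q_0^\alpha\|\to0$$
uniformly in $\alpha$ and $b$. Also $pw=w$ for constants $w\in V$. Thus $Jp$ maps the constants isomorphically onto $\operatorname{im}Jp$, with inverse bounded by $C$.

### Step 3. An exact subcomplex of finite rank

We use spectral projections with form coefficients, as in [BG]. Since $Q^\alpha-Q_0^\alpha$ has positive form degree, Step 2 shows that the resolvent of $Q^\alpha$ is bounded by $C$ on the circle $|z-1|=1/2$. Put
$$e^\alpha=\frac1{2\pi\sqrt{-1}}\oint_{|z-1|=1/2}(z-Q^\alpha)^{-1}dz.$$
This is a real $\Omega(B)$-linear projection of total degree zero. Its derivatives are bounded by $C_k$, and $e^\alpha_0-Q_0^\alpha\to0$.

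The operator $Q^\alpha$ maps $L^2\Omega(U_\alpha)$ boundedly into the graph space $\{\omega\in L^2:d\omega\in L^2\}$. It commutes with $\mathbb D$ on smooth forms with values in that space, by (6.1) and a cutoff near $\partial U_\alpha$. The identity $(z-Q^\alpha)^{-1}=z^{-1}+z^{-1}Q^\alpha(z-Q^\alpha)^{-1}$ shows that the resolvent preserves this space. So $e^\alpha$ commutes with $\mathbb D$.

The images of the $e^\alpha$ glue. On an overlap, $Q$ also induces an operator over $U_\alpha\cap U_\beta$, and restriction intertwines it with $Q^\alpha$. By (6.1), there is a map in the opposite direction whose compositions with restriction are these two operators. Each operator is invertible on the image of its spectral projection. So restriction is an isomorphism between those images. These identifications are compatible on triple overlaps.

We obtain a smooth bundle $\mathcal E$ of graded $\Lambda T^*B$-modules with differential $\mathbb D$. Define $T\omega=e^\alpha(\omega|_{U_\alpha})$, a global section of $\mathcal E$. Over $B(b_\alpha,5)$,
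$$\mathbb DT=Td,\qquad|\nabla^kT\omega|\le C_k\|\omega\|_{L^2(U_\alpha)}.\tag{6.3}$$

### Step 4. Frames and metric

Call homogeneous forms $\omega_1,\dots,\omega_N$ an *$\eta$-frame at $b$* if, in $L^2(M(b,2R))$:

- their Gram matrix is within $\eta$ of the identity times the volume of the Euclidean $2R$-ball;
- all $\|D\omega_l\|$ and $\|\iota_a\omega_l\|$ are at most $\eta$.

By Proposition 4.1 and (5.2), $o(1)$-frames exist along every base sequence. So there are $\eta_i\to0$ such that $\eta_i$-frames exist at all points. Conversely, an $o(1)$-frame converges on the ball to closed $V$-valued functions, and hence to a constant orthonormal basis of $V$.

Choose an $\eta_i$-frame $\omega^\alpha$ at each $b_\alpha$, and put $\sigma^\alpha=T\omega^\alpha$. By Step 2, the parts $\sigma_0^\alpha$ form a basis of $\operatorname{im}e_0^\alpha$ over $B(b_\alpha,5)$, with inverse Gram matrix bounded by $C$. The lowest form-degree part of any element of $\operatorname{im}e^\alpha$ is fixed by $e_0^\alpha$. Induction on form degree therefore shows that $\sigma^\alpha$ is a free $\Lambda T^*B$-basis of $\mathcal E$. The same induction bounds the coefficients of a section in this basis, and their derivatives, by those of the section.

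By (6.3), $\mathbb D\sigma^\alpha=o(1)$. For neighbouring indices, $\omega^\beta=\omega^\alpha O_{\alpha\beta}+o(1)$ in $L^2(U_\alpha)$, where $O_{\alpha\beta}$ is a constant grading-preserving orthogonal matrix. Hence $\sigma^\beta=\sigma^\alpha O_{\alpha\beta}+o(1)$. These estimates for the $\sigma^\alpha$ hold in every $C^k$ norm.

Let $E=\mathcal E/(\Lambda^{>0}T^*B\cdot\mathcal E)$. Each $\sigma^\alpha$ determines a local frame of $E$, a metric $h_\alpha$ making that frame orthonormal, and a splitting $j_\alpha:E\to\mathcal E$. Put $h=\sum\varphi_\alpha h_\alpha$ and $j=\sum\varphi_\alpha j_\alpha$. The splitting $j$ extends to an isomorphism $\Lambda T^*B\otimes E\cong\mathcal E$. It turns $\mathbb D$ into a flat superconnection $A$, and $T$ into a cochain map $\Omega(M)\to\Omega(B;E)$.

On overlaps, the $h_\alpha$ agree up to $o(1)$, and so do the $j_\alpha$. So in the local frames of $E$, and in every $C^k$ norm,
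$$h=1+o(1),\qquad A=d+o(1),\qquad T\omega^\alpha_l=(l\text{-th frame vector})+o(1).\tag{6.4}$$
All derivatives are bounded by constants $C_k$, by (6.3) and the Gram matrix bound.

Now orthonormalize the frames. To return to the original metric, multiply $h$ by $s^{-2q}$ on $E^q$, so that both Laplacians scale by $s^{-2}$. Since $s\ge r$, conclusions (1) and (2) of Theorem A hold.

## 7. Comparison of spectra

We remain at scale $s$. Put $D'=A+A^*$, and measure propagation in $B$. By (6.3), $\|T\|\le C$, and $T$ has propagation $\le R$.

If an operator $X$ has propagation at most a fixed $\rho$, then
$$\|X\|\le C(m)\sup_b\|X\mathbf 1_{B(b,\rho)}\|.\tag{7.1}$$
Indeed, partition $B$ into the cells of a maximal $\rho$-separated set. The images of forms supported over the cells overlap boundedly.

**Lemma 7.1.** *For each $\eta>0$ there is $L$ such that the cochain map $Y=\chi(LD')\,T\,\chi(LD)$ satisfies*
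$$\|Y^*Y-\chi^4(LD)\|\le\eta,\qquad\|YY^*-\chi^4(LD')\|\le\eta,\qquad L\|D'Y-YD\|\le\eta.$$

*Proof.* Fix a base sequence. Apply $T$ to representatives of a constant orthonormal basis of $V$ and project to $E$. By (6.4), this trivializes $E$ over any fixed ball, so that $(A,h)$ converges smoothly to the trivial connection on $V$.

Thus $T$ has a limit $T_\infty$ on $L^2(\mathbb R^m;\Lambda\otimes V)$. The operator $X=T_\infty-1$ has norm $\le C$ and propagation $\le R$. It commutes with $d$ and annihilates constant $V$-valued functions.

We claim that, for $g_1,g_2\in\{\chi(\lambda),\lambda\chi(\lambda)\}$,
$$\|g_1(LD)\,X\,g_2(LD)\|\to0\quad\text{as }L\to\infty,\tag{7.2}$$
uniformly over all $X$ with these four properties. Take any sequence of such operators and any $L_k\to\infty$. Dilate so that $L_k$ becomes $1$. The resulting operators $X_k$ have propagation tending to zero. By (7.1) and translation, it suffices to prove (7.2) on forms supported in a fixed ball. Since $g_1(D)$ and $g_2(D)$ are locally compact with finite propagation, it then suffices to show that $X_k\to0$ weakly.

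A weak limit of the $X_k$ has propagation zero, so it commutes with functions. It commutes with $d$, and hence with each $dx^a\wedge$. For a ball $O$ and $w\in V$, the form $X_k(\mathbf 1_Ow)$ is supported in a shrinking neighbourhood of $\partial O$. So the weak limit annihilates $\mathbf 1_Ow$, and therefore vanishes. This proves (7.2).

Now fix $L$, and take a bounded sequence of forms with bounded supports, on either $M$ or $B$. Applying $\chi(LD)$ or $\chi(LD')$ gives a sequence converging strongly to $\chi(LD)$ of its weak limit. On $M$, the weak limit means the projection to $\mathcal H$, and the assertion holds because the output is regular. On $B$, it follows from smooth convergence of coefficients, finite propagation and Rellich's lemma.

Hence the localized norms of the three operators in the lemma are bounded in the limit by the norms of the same expressions formed from
$$Y_\infty=\chi^2(LD)+\chi(LD)X\chi(LD).$$
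By (7.2), these are small for large $L$, uniformly in the base sequence. Now apply (7.1). ∎

**Lemma 7.2.** *Suppose the inequalities of Lemma 7.1 hold with $\eta$ small. Then $\lambda_{p,j}(M)$ and $\lambda_{p,j}(B;E)$ are $C\eta$-close whenever one is at most $\eta^2/L^2$. The constant $C$ is absolute.*

*Proof.* Multiply both differentials by $L$, so that $L=1$. On the mapping cone, put $\partial(\omega,\omega')=(-d\omega,\,Y\omega+A\omega')$. Then
$$\Box=\partial\partial^*+\partial^*\partial=\begin{pmatrix}D^2+Y^*Y&(D'Y-YD)^*\\ D'Y-YD&D'^2+YY^*\end{pmatrix}.$$
Up to an operator of norm $O(\eta)$, this is $q(D)\oplus q(D')$, where $q(\lambda)=\lambda^2+\chi^4(\lambda)$. Since $1-\chi^2\le\lambda^2$, we have $q\ge3/4$ and $q\ge\chi^2$.

So $\Box\ge1/2$, and $\kappa=\partial^*\Box^{-1}$ satisfies $\partial\kappa+\kappa\partial=1$ and $\|\kappa\|\le2$. Let $k,k'$ be the diagonal blocks of $\kappa$, and $Z$ its upper right block. Then
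$$dZ=ZA,\qquad ZY=1+dk+kd,\qquad YZ=1-Ak'-k'A.$$
In particular, the zero eigenvalues have equal multiplicities. Moreover $Z=Y^*q(D')^{-1}+O(\eta)$. As $q\ge\chi^2$, we get $\|Y\|,\|Z\|\le1+C\eta$.

Let $\mu_j$ and $\mu_j'$ be the positive eigenvalues of $d^*d$ and $A^*A$ in a given degree. We use the Cheeger–Dodziuk formula [D]:
$$\mu_j=\inf_F\ \sup_{0\ne\omega\in F}\frac{\|d\omega\|^2}{\operatorname{dist}(\omega,\ker d)^2},\tag{7.3}$$
where $F$ ranges over $j$-dimensional spaces of forms meeting $\ker d$ trivially.

Let $\omega$ lie in the span of the first $j$ coexact eigenforms. If $Az=0$, then $Z(Y\omega-z)$ equals $\omega+k\,d\omega$ plus a closed form. Therefore
$$\|Z\|\operatorname{dist}(Y\omega,\ker A)\ge(1-2\sqrt{\mu_j})\|\omega\|,\qquad\|AY\omega\|\le\|Y\|\sqrt{\mu_j}\,\|\omega\|.$$
By (7.3) for $A$, we get $\mu_j'\le(1+C\eta)\mu_j$ whenever $\mu_j\le4\eta^2$. The symmetric statement holds too. The positive spectrum in degree $p$ is the union of the lists $\mu_j$ in degrees $p$ and $p-1$. The lemma follows. ∎

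**End of the proof of Theorem A.** Choose $\eta$ small with $C\eta\le\varepsilon$, and then choose $L$ by Lemma 7.1. In the original metric, the spectra are $\varepsilon$-close below $\eta^2L^{-2}s_i^{-2}$. By (3.1), this level exceeds $r_i^{-2}/i$ for almost all $i$. So (1)–(3) hold for $(M_i,r_i)$, a contradiction. ∎

## 8. Proof of Theorem D

We let the base and the fibre of the Hopf fibration $S^3\to S^7\to S^4$ grow alternately along a radial variable. Each alternation traps an almost harmonic 3-form.

### Step 1. A weight with many peaks

Fix a small $\theta>0$. Put $p_{N+1}=\theta$, $q_k=p_{k+1}^3$ and $p_k=q_k^2$. Define continuous functions $b_*,c_*$ on $[0,1]$ as follows:

- on $[0,q_1]$, $b_*=t$ and $c_*=1$;
- on $[p_k,q_k]$, $b_*/t$ and $c_*$ are constant;
- on $[q_k,p_{k+1}]$, $b_*$ and $c_*/t$ are constant;
- on $[\theta,1]$, both are constant.

The weight $w=b_*^4/c_*^3$ is proportional to $t^4$ on $[p_k,q_k]$ and to $t^{-3}$ on $[q_k,p_{k+1}]$. Choose $\varphi_k\in C_c^\infty(p_k,p_{k+1})$ equal to $1$ on $[2p_k,p_{k+1}/2]$, with $|\varphi_k'|\le C/t$. Then
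$$\frac{\int\varphi_k'^2w}{\int\varphi_k^2w}\le C\Big(\frac{p_k^3}{q_k^5}+\frac{q_k^2}{p_{k+1}^4}\Big)\le C\theta^2.\tag{8.1}$$
The supports are disjoint, so this bound holds on the $N$-dimensional span of the $\varphi_k$.

Each $F\in\{b_*,c_*\}$ is nondecreasing, with $F/t$ nonincreasing. So the concave nondecreasing function $\inf_{0<s\le1}(1+t/s)F(s)$ lies between $F$ and $2F$. Reflect these two functions about $t=1$. Approximate them by Bernstein polynomials on $[0,2]$, which preserves concavity and endpoint values. Finally, add a small positive multiple of $t(2-t)$ to the first.

We obtain smooth functions $b_0,c_0$ on $[0,2]$ with
$$b_0''<0,\qquad b_0(0)=b_0(2)=0,\qquad c_0''\le0,\qquad c_0>0.$$
They are within a factor $3$ of $b_*,c_*$ on $[p_1,\theta]$. So (8.1) also holds for the weight $b_0^4/c_0^3$, with an absolute constant.

### Step 2. The metric

Put $b=\epsilon^2b_0$ and $c=\epsilon^3c_0$, with $\epsilon$ small. Following Cheeger [C], divide the metric $dt^2+b^2g_{S^7}+c^2g_{S^3}$ by the diagonal action of $Sp(1)$. The quotient metric on $(0,2)\times S^7$ is
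$$g=dt^2+b^2g_H+a^2g_V,\qquad a^{-2}=b^{-2}+c^{-2},$$
where $g_{S^7}=g_H+g_V$ is the Hopf splitting. The horizontal lift of a unit Hopf-vertical vector has components of length $\tau=a/b$ in $TS^7$ and $\sigma=a/c$ in $TS^3$.

The curvature operator upstairs is diagonal:

| Summand | Eigenvalue |
|---|---|
| $\partial_t\wedge TS^7$ | $-b''/b$ |
| $\partial_t\wedge TS^3$ | $-c''/c\ge0$ |
| $\Lambda^2TS^7$ | $\kappa=(1-b'^2)/b^2$ |
| $\Lambda^2TS^3$ | $(1-c'^2)/c^2\ge0$ |
| $TS^7\wedge TS^3$ | $-b'c'/(bc)$ |

Write the unit bivector of a tangent plane as $P=P_t+P_{HH}+P_{HV}+P_{VV}$. The component of its lift in $\Lambda^2TS^7$ has squared norm
$$x=|P_{HH}|^2+\tau^2|P_{HV}|^2+\tau^4|P_{VV}|^2.$$
The component in $TS^7\wedge TS^3$ has squared norm
$$\sigma^2|P_{HV}|^2+2\tau^2\sigma^2|P_{VV}|^2\le2(b/c)^2x.$$
The component in $\partial_t\wedge TS^7$ has squared norm at least $\tau^2|P_t|^2$. O'Neill's formula therefore gives
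$$\frac{4b\,|b'c'|}{c^3}\le\kappa\quad\Longrightarrow\quad\sec_g\ge\frac{\tau^4}{2}\min\Big(-\frac{b''}b,\ \kappa\Big).\tag{8.2}$$
The left side of the hypothesis is $O(\epsilon^{-2})$, while $\kappa\ge\mathrm{const}\cdot\epsilon^{-4}$. So $\sec_g>0$ for small $\epsilon$.

We now close the ends, keeping $\epsilon$ fixed. Take $t_1>0$ very small. To the left of $t_1$, replace $b$ by the arc $\rho\sin((t-t_0)/\rho)$ with the same value and slope at $t_1$. Here $0<t_0<t_1$, because $b'$ is small. Smooth the junction, keeping $b''<0$, and treat the other end in the same way. As $t_1\to0$, on the modified regions we have $|b'|\le1$, $b\to0$ and $\kappa\to\infty$. So (8.2) still applies. It gives a positive lower bound up to the poles, where $\tau\to1$.

The resulting metric on $S^8$ is $C^2$. Indeed, in normal coordinates $z\in\mathbb R^8$ for the round cap,
$$g=g_{\rm cap}-\frac{(b/|z|)^4}{b^2+c^2}\sum_{l=1}^3\langle I_lz,dz\rangle^2,$$
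where the $I_l$ are the quaternionic structures. The coefficients of the last term are homogeneous quadratic polynomials times a smooth function of $|z|$, and such products are $C^2$. Thus $g$ has positive sectional curvature, and its diameter is at most $2$.

### Step 3. The eigenvalues

Let $\nu$ be the vertical volume form of the unit Hopf fibration. A constant multiple of the Chern–Simons form of the Hopf connection has the form $\gamma=\nu+\gamma'$. Here $\gamma'$ has vertical degree one and horizontal degree two, and $d\gamma$ is horizontal. Thus
$$|\nu|_g=a^{-3},\qquad|\gamma'|_g\le Ca^{-1}b^{-2},\qquad|d\gamma|_g\le Cb^{-4}.$$

Let $\varphi$ lie in the span of the $\varphi_k$. The form $\varphi\nu$ is coclosed, because $*(\varphi\nu)$ is a function of $t$ times $dt\wedge\mathrm{vol}_{S^4}$. Since $H^3(S^8)=0$, it is orthogonal to all closed forms. Also $\langle\varphi\gamma,\varphi\nu\rangle=|\varphi\nu|^2$ pointwise. So $\operatorname{dist}(\varphi\gamma,\ker d)\ge\|\varphi\nu\|$, and
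$$\frac{\|d(\varphi\gamma)\|^2}{\operatorname{dist}(\varphi\gamma,\ker d)^2}\le C\,\frac{\int\big[(1+a^4b^{-4})\varphi'^2+a^6b^{-8}\varphi^2\big]\,b^4a^{-3}\,dt}{\int\varphi^2\,b^4a^{-3}\,dt}.$$

On $[p_1,\theta]$, as $\epsilon\to0$, we have $a/c\to1$, $a/b\to0$ and $a^6b^{-8}=O(\epsilon^2)$. By (8.1) and (7.3), $\lambda_{3,N}\le C\theta^2$ for small $\epsilon$.

A sufficiently close smooth approximation of $g$ in $C^2$ still has positive curvature. By (7.3), it satisfies the same eigenvalue bound with a larger absolute constant. Rescale it to diameter $1$. Since $\theta$ was arbitrary, Theorem D follows. ∎

## References

- [AT] C. Anné, J. Takahashi, *Small eigenvalues of the rough and Hodge Laplacians under fixed volume*, arXiv:2106.12814; *Small eigenvalues of the Hodge-Laplacian with sectional curvature bounded below*, arXiv:2506.11579.
- [Bé] P. Bérard, *From vanishing theorems to estimating theorems: the Bochner technique revisited*, Bull. Amer. Math. Soc. 19 (1988).
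- [BG] J.-M. Bismut, S. Goette, *Families torsion and Morse functions*, Astérisque 275 (2001).
- [BL] J.-M. Bismut, J. Lott, *Flat vector bundles, direct images and higher real analytic torsion*, J. Amer. Math. Soc. 8 (1995).
- [C] J. Cheeger, *Some examples of manifolds of nonnegative curvature*, J. Differential Geom. 8 (1973).
- [CC1] J. Cheeger, T. Colding, *Lower bounds on Ricci curvature and the almost rigidity of warped products*, Ann. of Math. 144 (1996).
- [CC2] J. Cheeger, T. Colding, *On the structure of spaces with Ricci curvature bounded below, I and III*, J. Differential Geom. 46 (1997) and 54 (2000).
- [CFG] J. Cheeger, K. Fukaya, M. Gromov, *Nilpotent structures and invariant metrics on collapsed manifolds*, J. Amer. Math. Soc. 5 (1992).
- [CGT] J. Cheeger, M. Gromov, M. Taylor, *Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds*, J. Differential Geom. 17 (1982).
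- [D] J. Dodziuk, *Eigenvalues of the Laplacian on forms*, Proc. Amer. Math. Soc. 85 (1982).
- [E] *Eigenvalue estimates of the Hodge Laplacian under lower Ricci curvature bound*, arXiv:2602.11913; *A Cheng-type eigenvalue-comparison theorem for the Hodge Laplacian*, arXiv:2603.10633.
- [GM] S. Gallot, D. Meyer, *Opérateur de courbure et laplacien des formes différentielles d'une variété riemannienne*, J. Math. Pures Appl. 54 (1975).
- [GW] R. Greene, H. Wu, *$C^\infty$ approximations of convex, subharmonic, and plurisubharmonic functions*, Ann. Sci. École Norm. Sup. 12 (1979).
- [H] S. Honda, *Spectral convergence under bounded Ricci curvature*, J. Funct. Anal. 273 (2017).
- [L1] J. Lott, *Collapsing and the differential form Laplacian: the case of a smooth limit space*, Duke Math. J. 114 (2002).
- [L2] J. Lott, *Collapsing and the differential form Laplacian: the case of a singular limit space*, arXiv:math/0201289.
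- [L3] J. Lott, *Remark about the spectrum of the $p$-form Laplacian under a collapse with curvature bounded below*, Proc. Amer. Math. Soc. 132 (2004).
- [L4] J. Lott, *Collapsing with a lower bound on the curvature operator*, arXiv:1204.6677.
- [L5] J. Lott, *Eigenvalue estimates and differential form Laplacians on Alexandrov spaces*, arXiv:1705.08400.
- [LY] P. Li, S.-T. Yau, *On the parabolic kernel of the Schrödinger operator*, Acta Math. 156 (1986).
- [P] A. Petrunin, *Semiconcave functions in Alexandrov's geometry*, Surveys in Differential Geometry XI (2007).
- [Y] T. Yamaguchi, *Collapsing and pinching under a lower curvature bound*, Ann. of Math. 133 (1991).
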